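# An injectivity criterion for all affine algebraic supergroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the injective modules, of any dimension, over any affine algebraic supergroup in characteristic different from 2. The criterion involves only Duflo–Serganova functors and modules over ordinary group schemes. As a consequence, projectivity and cohomological nilpotence over any finite supergroup scheme in odd characteristic are detected on products of multiparameter supergroups with elementary abelian $p$-groups. We also show that Zubkov's parabolic injectivity criterion fails as stated for $\mathrm{GL}(2|2)$, and we prove a corrected version.

## 1. Introduction

Let $k$ be a field of characteristic $\ne2$. A *supergroup* is an affine group superscheme of finite type. Subgroups are closed, and modules are rational supermodules of arbitrary dimension. For a supergroup $\mathbb G$ we write $G$ for its even subgroup scheme and $V$ for the odd part of $\mathfrak g=\operatorname{Lie}\mathbb G$. For $x\in V$ put $x^2=\frac12[x,x]$. The letters $K,K'$ always denote algebraically closed extensions of $k$.

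### Previous results

**Supergroups with a parabolic pair.** Suppose $V=\mathfrak g_+\oplus\mathfrak g_-$, with both summands abelian and $G$-stable. Let $\mathbb P_\pm$ be the subgroup with even part $G$ and odd part $\mathfrak g_\pm$. For connected $\mathbb G$ in characteristic $p$, Zubkov [Z, Theorem 8.10] considers *weakly restricted* modules $M$, meaning that $\dim\operatorname{Hom}_{\mathbb G}(W,M)<\infty$ for all finite-dimensional $W$. He states that such an $M$ is injective if and only if:

- **(Z1)** over each Frobenius kernel $\mathbb G_r$, $M$ is a direct sum of finite-dimensional modules;
- **(Z2)** $M$ is injective over $\mathbb P_+$ and over $\mathbb P_-$.

The model is the characteristic zero criterion for finite-dimensional modules in [GHSS, Theorem 10.4].

**Characteristic zero.** Serganova–Sherman [SS] and Serganova–Vaintrob [SV] used splitting subgroups to obtain projectivity criteria for simple and almost simple complex supergroups with $G$ reductive. A Chouinard-type theorem for complex supergroups with $G$ reductive, by Pevtsova, Serganova and Sherman, is announced in [SSV, §1.7].

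**Finite supergroup schemes.** Benson, Iyengar, Krause and Pevtsova [BIKP2] proved that elementary subgroups detect projectivity and nilpotence when $\mathbb G$ is finite and *unipotent*. They pose the general case as a problem. Drupieski and Kujawa [DK, §1.2] call it the main obstacle to their support theory for non-unipotent infinitesimal supergroups, and suggest multiparameter supergroups as the detecting family.

### New results

An *odd point* is a pair $(K,x)$ with $0\ne x\in V_K$. We attach three subgroups of $\mathbb G_K$ to it:

- $C_x\subseteq G_K$, the scheme-theoretic stabilizer of $x$;
- $D_x\subseteq C_x$, the smallest subgroup scheme whose Lie algebra contains $x^2$, which is central in $C_x$ (see §4);
- $\mathbb H_x$, the subgroup with even part $C_x$ and odd part $Kx$.

Call $x$ *homological* if $x^2$ is semisimple. For such $x$ the Duflo–Serganova functor is
$$DS_x(L)=\ker(x|_L)\big/x\bigl(\ker(x^2|_L)\bigr).$$

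**Theorem A.** *For any supergroup $\mathbb G$ and any $\mathbb G$-module $M$, the following are equivalent.*

1. *$M$ is injective.*
2. *$M|_G$ is injective, and $M_K$ has finite injective dimension over $\mathbb H_x$ for every odd point $(K,x)$.*
3. *The following three conditions hold:*
   - **(a)** *$M|_G$ is injective;*
   - **(b)** *$DS_x(M_K)=0$ for every homological odd point;*
   - **(c)** *$\ker(x|_{M_K})$ has finite injective dimension over the ordinary group scheme $C_x/D_x$, for every odd point.*

*In characteristic zero, (c) is automatic. If in addition $\dim M<\infty$, it suffices to check (b) for $K=\bar k$.*

We assume no parabolic pair, reductivity, smoothness or connectedness, and no finiteness condition on $M$. The special case with $k=\mathbb C$ and $G$ reductive may overlap with the announced work mentioned above, which I have not seen.

**Theorem B.** *Let $\mathbb G$ be any finite supergroup scheme in characteristic $p\ge3$. Let $\mathbb E$ range over the subgroups of all $\mathbb G_K$ of the form $\mathbb M\times(\mathbb Z/p)^s$, with $\mathbb M$ a multiparameter supergroup (see §5).*

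1. *A module $M$ is projective if and only if every $M_K|_{\mathbb E}$ is projective.*
2. *Let $\Lambda$ be a unital associative $\mathbb G$-superalgebra. A homogeneous class $\zeta\in H^n(\mathbb G,\Lambda)$, $n>0$, is nilpotent if and only if every $\zeta_K|_{\mathbb E}$ is nilpotent.*

This solves the detection problem of [BIKP2] and [DK].

**Theorem C.**

1. *For $\mathrm{GL}(2|2)$ over an algebraically closed field of characteristic $p\ge3$, there is a weakly restricted module that satisfies (Z1) and (Z2) and is not injective.*
2. *Let $V=\mathfrak g_+\oplus\mathfrak g_-$ be as above. Suppose a central cocharacter $z$ of $G$ has positive weights on $\mathfrak g_+$ and negative weights on $\mathfrak g_-$. Then a module is injective if and only if it satisfies (Z2) and is a direct sum of submodules, each having finitely many $z$-weights.*

Part 1 refers to the March 2025 arXiv text of [Z]; I have not compared the journal version. Part 2 covers the examples listed there: $\mathrm{GL}(m|n)$, $\mathrm{SL}(m|n)$ with $m\neq n$, and $\mathrm P(n)$.

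The main new argument, in §3, is an induction over invariant closed subsets of $V$. It uses three known ideas: the relative Koszul complex (see [BKN, GHSS]), Mislin's construction of Tate cohomology [Mi], and the use of transcendental extensions in Dade's lemma by Benson, Carlson and Rickard [BCR]. The counterexample adapts the construction of mock injective modules in [HNS].

## 2. Preliminaries

We use the following standard facts; see [Ma, MZ1, MZ2, Z0], and [J, I.3–I.6] for the homological formalism. Cohomology groups include both parities.

**(F1)** Supergroups are equivalent to Harish-Chandra pairs, and we write $\mathbb G=(G,V)$. Subgroups and quotients are computed on pairs. One has $[x^2,x]=0$. A $\mathbb G$-module is a $G$-supermodule with an equivariant action of $V$ by odd operators, such that the square of the operator $x$ is the action of $x^2\in\operatorname{Lie}G$.

**(F2)** The tensor product of an injective module with any module is injective. A module $L$ has injective dimension at most $n$ if and only if $H^{n+1}(\mathbb G,W\otimes L)=0$ for all simple $W$. Cohomology commutes with field extension, and injectivity is preserved and reflected by it. There is a Hochschild–Serre spectral sequence for normal subgroups.

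**(F3)** An injective $\mathbb G$-module has finite injective dimension over any subgroup $\mathbb H$. Indeed, $\mathbb G/\mathbb H$ is a noetherian superscheme [MZ1], and $H^i(\mathbb H,W\otimes k[\mathbb G])$ is the cohomology of the associated sheaf on it (as in [J, I.5.12]). This vanishes for $i>\dim G$.

If $\mathbb G/\mathbb H$ is affine, then restriction preserves injectives, induction is exact, and Shapiro's lemma holds. This applies when $\mathbb H$ is finite, is normal, or contains $G$.

**(F4)** Write $\operatorname{Ind}=\operatorname{Ind}_G^{\mathbb G}$, so that $\operatorname{Ind}W=\operatorname{Hom}_{U(\mathfrak g_0)}(U(\mathfrak g),W)$. The PBW theorem gives a finite decreasing $G$-stable filtration $\mathcal F^m$ of $\operatorname{Ind}W$ with quotients $W\otimes\Lambda^mV^*$. An element $x\in V$ maps $\mathcal F^m$ to $\mathcal F^{m-1}$ and induces contraction with $x$ on the quotients.

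In particular $B=\operatorname{Ind}k$ is finite-dimensional. For a $\mathbb G$-module $L$ we have $\operatorname{Ind}L\cong B\otimes L$, and this is injective if $L|_G$ is.

### Curved modules

We now work over $K$ and omit base-change subscripts. Let $S=K[V]$ be the ordinary polynomial ring, regarded as purely even. Let $\tilde G=G\times\mathbf G_m$ act on $V$ by $(g,t)v=t^{-1}gv$. The $\mathbf G_m$-weights then give the usual grading of $S$.

Choose dual bases $x_i$ of $V$ and $\xi_i$ of $V^*$. Write the quadratic map $v\mapsto v^2$ as $\sum_aq_a\otimes e_a\in S_2\otimes\operatorname{Lie}G$. On any $G$-equivariant $S$-module $F$ define
$$\theta_F(f)=\sum_aq_a\,(e_af).$$
The derivation $\theta_S$ sends $\xi\in V^*$ to the function $v\mapsto-\xi([v^2,v])$. Hence $\theta_S=0$.

A *curved module* is a $\tilde G$-equivariant $S$-supermodule $F=\bigoplus_{j\in\mathbb Z}F_j$ with an odd, $S$-linear, $G$-equivariant operator $\delta$ of degree one such that $\delta^2=\theta_F$. An example is $S$ with $\delta=0$.

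Curved modules form an abelian category. If $I$ is a $\tilde G$-stable ideal, then $IF$ is a subobject of $F$. Every curved module is the directed union of its finitely generated subobjects. Indeed, a finite-dimensional $\tilde G$-stable subsuperspace $W$ lies in the subobject $S(W+\delta W)$.

For a curved module $F$ and a $\mathbb G$-module $L$, define an operator on $F\otimes L$ by
$$d(f\otimes l)=\delta f\otimes l+(-1)^{|f|}\sum_i\xi_if\otimes x_il .$$
It is $G$-equivariant. The cross terms in $d^2$ cancel, so
$$d^2=\theta_F\otimes1+\sum_a q_a\otimes e_a=\theta_{F\otimes L}.$$
This vanishes on $G$-invariants. Thus
$$\mathcal C^j(F,L)=(F_j\otimes L)^G$$
is a cochain complex. If $L|_G$ is injective, $\mathcal C(F,L)$ is exact in $F$ by (F2). For fixed $F$, it is exact on short exact sequences of $\mathbb G$-modules that are injective over $G$.

**Lemma 2.1.** *If $L|_G$ is injective, then $H^j\mathcal C(S,L)\cong H^j(\mathbb G,L)$ as vector spaces.*

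*Proof.* In degree zero both sides are $L^{\mathbb G}$. The embedding $L\to\operatorname{Ind}L$ has injective target and $G$-injective cokernel. By dimension shifting, it suffices to show that $\mathcal C(S,\operatorname{Ind}L)$ is exact in positive degrees.

Filter this complex by the subcomplexes with terms $(S_j\otimes\mathcal F^{m-j})^G$. The filtration is finite in each degree. Its $m$-th quotient is the complex of $G$-invariants in $L$ tensored with the Koszul complex
$$\Lambda^mV^*\to S_1\otimes\Lambda^{m-1}V^*\to\dots\to S_m .$$
For $m>0$ this tensor product is a bounded exact complex of injective $G$-modules, so its invariants are exact. For $m=0$ it is concentrated in degree zero. ∎

**Lemma 2.2.** *Let $\mathbb H=(C,Kx)$, where $C$ fixes $x$. Suppose an $\mathbb H$-module $L$ has an odd $C$-equivariant operator $\eta$ with $x\eta+\eta x=1$. Then $L$ is a direct summand of $\operatorname{Ind}_C^{\mathbb H}L$.*

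*Proof.* Here $B$ has a $C$-invariant basis $1,\tau$, with $\tau$ odd and $x\tau=1$. The map $1\otimes l\mapsto l$, $\tau\otimes l\mapsto\eta l$ is an $\mathbb H$-linear retraction of $B\otimes L$ onto $L$. ∎

## 3. Reduction to a single odd element

This section proves (2)⇒(1) in Theorem A. Assume that $M$ satisfies (2). So does $W\otimes M$ for every module $W$. By (F2), it is therefore enough to prove that $H^1(\mathbb G,M)=0$.

### Step 1. A cohomology theory on curved modules

Let $P=B^*\otimes B$, and let $\Omega$ be the kernel of the evaluation map $P\to k$. Put $M_m=M\otimes\Omega^{\otimes m}$. There are exact sequences
$$0\to M_{m+1}\to M_m\otimes P\to M_m\to0 .$$
All terms are injective over $G$, and the middle term is injective over $\mathbb G$ by (F4). For a curved module $F$ over any $K$, use the connecting maps to define
$$h^j(F)=\varinjlim_m H^{j+m}\mathcal C(F,M_m),\qquad j\in\mathbb Z.$$
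Call $F$ *null* if $h^j(F)=0$ for all $j$. We record four properties.

- Short exact sequences of curved modules give long exact sequences for $h$. The two kinds of connecting maps anticommute, which is corrected by alternating signs before taking the colimit. So if two terms of a short exact sequence are null, the third is null.
- The functors $h^j$ commute with directed unions and with field extension.
- If $F_j=0$ for $j\gg0$, then $F$ is null.
- $h^1(S)\cong H^1(\mathbb G,M)\otimes K$. This follows from Lemma 2.1, which also shows that all transition maps are isomorphisms in this case.

It therefore suffices to show that every curved module is null.

### Step 2. The induction

Call a nonempty closed subset $Z\subseteq V_K$ *$G$-irreducible* if $\tilde G(K)$ preserves it and permutes its irreducible components transitively. We prove the following statement by induction on $e$.

> $(*_e)$ For every $K$ and every $G$-irreducible $Z\subseteq V_K$ of dimension at most $e$, there is a $\tilde G$-stable ideal $I$ with zero set $Z$ such that all curved modules killed by $I$ are null.

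Statement $(*_e)$ implies that every curved module $F$ supported on a closed set of dimension at most $e$ is null. To see this, we may assume $F$ is finitely generated. Its support is a finite union of $G$-irreducible sets, with ideals $I_1,\dots,I_r$ given by $(*_e)$. A power of $I_1\cdots I_r$ kills $F$. Hence $F$ has a finite filtration in which each quotient is killed by some $I_i$. In particular, $(*_{\dim V})$ will finish the proof.

For $e=0$ we have $Z=\{0\}$, and we take $I=S_{>0}$. A curved module killed by $I$ is a union of finite-dimensional ones, so it is null.

Now assume $(*_{e-1})$, and let $Z$ be $G$-irreducible of dimension $e\geq 1$. The induction hypothesis has the following consequence, over every $K$.

> $(\dagger)$ Let a morphism between curved modules supported on $Z$ be an isomorphism over a dense open subset of $Z$. Then its kernel and cokernel are null, so it induces an isomorphism on $h$.

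### Step 3. The case where $Z$ has a dense orbit

Let $x\ne0$ be a point of the dense orbit. Let $N\subseteq G$ be the stabilizer of the line $Kx$, and let $\chi$ be the character by which it acts on that line. The stabilizer of $x$ in $\tilde G$ is $N$, embedded by $n\mapsto(n,\chi(n))$.

Put $\mathbb N=(N,Kx)$. The subgroup $\mathbb H_x$ is normal in $\mathbb N$, and the quotient is a subgroup of $\mathbf G_m$, hence linearly reductive. By hypothesis (2) and the spectral sequence, $M$ has finite injective dimension over $\mathbb N$.

Let $I$ be the kernel of the map $S\to K[\tilde G]$ given by the orbit of $x$. The map $O=\tilde G/N\to V$ is an immersion [DG, III.3.5.2]. So $O$ is a dense open subscheme of $\operatorname{Spec}S/I$, whose underlying set is $Z$.

For an $\mathbb N$-module $W$, put
$$J(W)=\{\varphi:\tilde G\to W\mid\varphi(an)=n^{-1}\varphi(a)\text{ for }n\in N\}.$$
This is the induced $\tilde G$-module, and the formulas are understood on functors of points. It is an $S/I$-module through the orbit map. Define
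$$(\delta\varphi)(g,t)=t^{-1}x\,\varphi(g,t).$$
The relation $nxn^{-1}=\chi(n)x$ shows that $\delta\varphi\in J(W)$. The operator $\delta$ is odd, $S$-linear, $G$-equivariant and of degree one.

To compute $\theta$, note that the orbit map sends $(g,t)$ to $t^{-1}gx$, whose square is $t^{-2}\operatorname{Ad}(g)x^2$. Left translation by this element at $(g,t)$ equals right translation by $t^{-2}x^2$. Since $x^2\in\operatorname{Lie}N$ and $d\chi(x^2)=0$, we get
$$(\theta\varphi)(g,t)=t^{-2}x^2\varphi(g,t)=(\delta^2\varphi)(g,t).$$
Thus $J(W)$ is a curved module.

By faithfully flat descent, taking the fibre at $x$ is an equivalence from equivariant quasi-coherent sheaves on $O$ to $N$-modules. The module $J(W)$ is the space of sections of the sheaf corresponding to $W$, and it restricts to that sheaf on $O$. So $J$ is left exact, and it becomes exact after restriction to $O$.

**Claim.** *Every $J(W)$ is null.*

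For a $\mathbb G$-module $L$, evaluation at the identity identifies $\mathcal C^j(J(W),L)$ with the space of $\chi^j$-semi-invariants of $N$ in $W\otimes L$. The differential becomes the diagonal action of $x$. In degrees $j\ge0$ this is exactly the complex of Lemma 2.1 for the supergroup $\mathbb N$ and the module $W\otimes L$.

If $W\otimes M$ is injective over $\mathbb N$, then so is each $W\otimes M_m$. The complexes $\mathcal C(J(W),M_m)$ are then exact in positive degrees, and $J(W)$ is null.

In general, use induction on the injective dimension of $W\otimes M$ over $\mathbb N$, which is finite. If it is positive, choose an exact sequence $0\to W\to Q\to W'\to0$ with $Q$ injective. Then $J(Q)$ is null by the previous paragraph, and $J(W')$ is null by induction. The sequence
$$0\to J(W)\to J(Q)\to J(W')$$
is exact. The cokernel of its last map is supported on $Z\setminus O$, hence is null. So $J(W)$ is null, proving the claim.

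Now let $F$ be a curved module killed by $I$. Its fibre $F_x=F/\mathfrak m_xF$ is an $N$-module. On it we have $n\delta n^{-1}=\chi(n)\delta$, and $\delta^2$ is the action of $x^2$. By (F1), $F_x$ is an $\mathbb N$-module with $x$ acting as $\delta$. The map
$$F\to J(F_x),\qquad f\mapsto\bigl(a\mapsto a^{-1}f\bmod\mathfrak m_x\bigr)$$
is a morphism of curved modules, and it is an isomorphism over $O$ by descent. By $(\dagger)$ and the claim, $F$ is null.

### Step 4. The case where $Z$ has no dense orbit

Rosenlicht's theorem [R] implies that a connected smooth group acting on an irreducible variety without a dense orbit has a nonconstant invariant rational function. Apply this to the identity component of $\tilde G_{\rm red}$ and one component of $Z$. The resulting invariant field has positive transcendence degree, and this remains true after taking invariants of a finite group. Hence there is a nonconstant function invariant under the whole stabilizer of that component in $\tilde G(K)$.

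Transport this function to the other components. We obtain a dense stable open subset $U\subseteq Z$ and a $\tilde G(K)$-invariant regular function $f_0$ on $U$ that is nonconstant on every component.

We need a function that is invariant in the scheme-theoretic sense. In characteristic zero, give $Z$ its reduced structure and put $f=f_0$.

In characteristic $p$, let $\mathfrak r$ be the radical ideal of $Z$, and let $\mathfrak n$ be the nilradical of $K[\tilde G]$. The coaction maps $\mathfrak r$ into $\mathfrak r\otimes K[\tilde G]+S\otimes\mathfrak n$. So for a large power $q$ of $p$, the $q$-th powers of the elements of $\mathfrak r$ generate a $\tilde G$-stable ideal. Give $Z$ and $U$ the corresponding scheme structure.

For a large power $q'$ of $p$, the $q'$-th powers of local lifts of $f_0$ glue to a function $f\in\mathcal O(U)$. Its pullbacks to $\tilde G\times U$ by the action and by the projection agree on $K$-points, so they differ by a nilpotent. After replacing $f$ by a further $p$-power, they are equal.

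In either characteristic, $f$ is now $\tilde G$-invariant and nonconstant on each component of $U$. Let $y$ be an invariant variable of degree zero, and put
$$\mathfrak b=\ker\bigl(S[y]\to\mathcal O(U),\ y\mapsto f\bigr),\qquad I=\mathfrak b\cap S .$$
Both ideals are stable, and $I$ has zero set $Z$. The inclusions $S/I\subseteq S[y]/\mathfrak b\subseteq\mathcal O(U)$ are isomorphisms over $U$.

Let $F$ be a curved module killed by $I$, and put $F'=F[y]/\mathfrak bF[y]$. This is a curved module, and $F\to F'$ is an isomorphism over $U$. By $(\dagger)$,
$$h^j(F)\cong H:=h^j(F').$$
Multiplication by $y$ is an endomorphism of $F'$, so $H$ is a $K[y]$-module.

Take any $K'\supseteq K$ and $\lambda\in K'$. The endomorphism $y-\lambda$ of $F'_{K'}$ is invertible over the dense open set $\{f\ne\lambda\}\subseteq U_{K'}$. By $(\dagger)$ over $K'$, the operator $y-\lambda$ is bijective on $H\otimes_KK'$.

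Taking $K'=K$ shows that $H$ is a vector space over $K(y)$. Now take $K'=\overline{K(y)}$, and let $\lambda\in K'$ be the element $y$. The surjection
$$H\otimes_KK'\to H\otimes_{K(y)}K'$$
kills the image of the bijective operator $y\otimes1-1\otimes\lambda$. Its target is therefore zero, so $H=0$.

Thus $F$ is null. This proves $(*_e)$, and with it (2)⇒(1). ∎

## 4. Completion of the proof of Theorem A

The implication (1)⇒(2) is (F3). For (2)⇔(3), fix an odd point $(K,x)$ and work over $K$. Write $C,D,\mathbb H$ for $C_x,D_x,\mathbb H_x$.

The element $x^2$ lies in $(\operatorname{Lie}C)^C$, which is the Lie algebra of the centre of $C$. So $D$ is central in $C$. Hence $\mathbb U=(D,Kx)$ is normal in $\mathbb H$, with quotient $C/D$. Minimality of $D$ gives the following.

- For every $D$-module $L$, we have $L^D=\ker(x^2|_L)$.
- If $x$ is homological, then $D$ is diagonalizable.
- In characteristic $p$, $D$ has height at most one. Its group algebra is $K[y]/(\psi)$, where $y=x^2$ and $\psi$ is a nonzero $p$-polynomial.
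- In characteristic zero, if $x$ is not homological, then $D=T\times\mathbf G_a$ for a torus $T$.

In characteristic zero, every ordinary affine algebraic group has finite cohomological dimension. So (c) is automatic there.

**Proposition 4.1.** *Suppose $M|_G$ is injective. Then $M$ has finite injective dimension over $\mathbb H$ if and only if (b) and (c) hold at $x$. Here (b) is vacuous if $x$ is not homological.*

*Proof.* First suppose that the characteristic is zero and $x$ is not homological. Modules over $\mathbb U/T=(\mathbf G_a,Kx)$ are $K[x]$-supermodules on which $x$ is locally nilpotent. They have injective dimension at most one. By the spectral sequence, $\mathbb U$ and then $\mathbb H$ have finite cohomological dimension. So both sides of the equivalence hold.

In all other cases $D$ is diagonalizable or finite, so $M|_D$ is injective. Lemma 2.1 for $\mathbb U$ gives
$$H^0(\mathbb U,M)=\ker x,\qquad H^j(\mathbb U,M)=\ker x\big/x(\ker x^2)\quad(j\ge1).\tag{4.1}$$

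Suppose $x$ is not homological, so the characteristic is $p$. Then $\psi$ is inseparable, and $y^2$ divides $\psi$. Since $M$ is projective over $K[y]/(\psi)$, we have $\ker y=(\psi/y)M\subseteq yM$. If $xm=0$, we can therefore write $m=x^2w=x(xw)$, and $x^2(xw)=xm=0$. So the higher groups in (4.1) vanish.

If $x$ is homological, the higher groups in (4.1) all equal $DS_xM$. Finite injective dimension over $\mathbb H$ implies the same over $\mathbb U$, and therefore forces (b).

We may thus assume, in proving either direction, that $H^{j}(\mathbb U,M)=0$ for $j>0$. The spectral sequence then gives
$$H^i(\mathbb H,W\otimes M)\cong H^i(C/D,\,W\otimes\ker x)\tag{4.2}$$
for every $C/D$-module $W$. So finite injective dimension over $\mathbb H$ implies (c).

Conversely, assume (c), and let $W$ be a simple $\mathbb H$-module. The kernel of $x$ on $W$ is a submodule, so $x$ is zero or invertible on $W$.

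If $x$ is zero, then $W$ is a $C/D$-module and (4.2) applies. If $x$ is invertible, apply Lemma 2.2 to $W$ with $\eta=\frac12x^{-1}$. It shows that $H^i(\mathbb H,W\otimes M)$ is a summand of $H^i(C,W\otimes M)$, and $M$ has finite injective dimension over $C$ by (F3).

In both cases the cohomology vanishes above a bound independent of $W$. Now use (F2). ∎

It remains to prove the last assertion of Theorem A. If $\dim M<\infty$, the condition that $x$ is nonzero and homological with $DS_xM\ne0$ defines a constructible subset of $V$ over $\bar k$. If this set has a $K$-point, it has a $\bar k$-point. This completes the proof of Theorem A. ∎

**Sharpness.** The following examples show that the conditions cannot be simplified in the obvious ways.

1. *Square-zero elements do not suffice.* For $\mathrm Q(1)$, every odd point is homological with $x^2\ne0$. The trivial module satisfies (a) and (c), but not (b).

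2. *Field extensions are needed.* Let $k=\bar k$, $G=1$ and $\dim V=2$. Let a basis of $V$ act on $k(t)\oplus\Pi k(t)$ by $1$ and $t$ from the even part to the odd part, and by zero on the odd part. Here $\Pi$ is parity change. This module satisfies (b) over $k$, but not over $\overline{k(t)}$.

3. *Condition (c) is needed in characteristic $p$, even at non-homological points.* Take the finite supergroup with group algebra $k[u,v]/(u^{p^2},u^p+v^2)$, where $u$ is even, $v$ is odd, and both are primitive. It has no homological odd points. Put $R=k[u]/(u^{p^2})$, and let $v$ act on $R\oplus\Pi R$ by $u$ in one direction and $-u^{p-1}$ in the other. Then (a) and (b) hold. The module has the same dimension as the group algebra, which is local, but it needs two generators. So it is not injective.

## 5. Finite supergroup schemes

Let $\operatorname{char}k=p\ge3$. Over a finite supergroup scheme, being projective, being injective and having finite injective dimension are equivalent.

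Drupieski and Kujawa [DK, §§2.1–2.2] define a Hopf superalgebra
$$\mathsf P_r=K[u_0,\dots,u_{r-1},v]/(u_0^p,\dots,u_{r-2}^p,\ u_{r-1}^p+v^2),$$
which is commutative in the ungraded sense. We need three of its properties.

- The element $v$ is odd and primitive, and the $u_i$ are even.
- The element $\Delta u_i-u_i\otimes1-1\otimes u_i$ involves only the $u_j$ with $j<i$.
- The quotient $\mathsf P_r/(v)$ is the group algebra of $\mathbf G_{a(r)}$.

The *multiparameter supergroups* are those whose group algebra is a finite-dimensional Hopf quotient of some $\mathsf P_r$. They are infinitesimal. Hence the supergroups in Theorem B are exactly those whose group algebra is a finite-dimensional Hopf quotient of $\mathsf P_r\otimes K\Gamma$, with $\Gamma=(\mathbb Z/p)^s$. We call them *test supergroups*. The *elementary* supergroups of [BIKP2] are those given by quotients in which $u_{r-1}$ is nilpotent.

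We use two known theorems, both valid for modules of any dimension.

- **(D1)** [FP, BIKP1] A module over an ordinary finite group scheme is projective if, after every field extension, it is projective over every unipotent subgroup scheme. This follows from detection by $\pi$-points, which factor through such subgroups.
- **(D2)** [BIKP2, Theorem 1.2] A module over a finite unipotent supergroup scheme is projective if, after every field extension, it is projective over every elementary subgroup.

Algebraically closed extensions suffice in both statements, by (F2).

**Lemma 5.1.** *Let $\mathbb E=(E,Kx)$ be finite, with $E$ fixing $x$. Let $T$ be the diagonalizable part of $D=D_x$. If $\mathbb E/T$ is elementary, then $\mathbb E$ is a test supergroup.*

*Proof.* Choose a Hopf surjection $\pi$ from $\mathsf P_r\otimes K\Gamma$ onto the group algebra of $\mathbb E/T$. The element $\pi(v)$ is a nonzero odd primitive, so after rescaling $x$ we may assume $\pi(v)=x$. The group $E/T$ is commutative and unipotent. Killing $v$ shows that $E/D$ is a quotient of $A=\mathbf G_{a(r)}\times\Gamma$.

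We first show that $E$ is commutative. Its commutator map takes values in the central subgroup $T$. It is therefore an alternating bimultiplicative map, and it factors through $E/D\times E/D$. Composing with characters of $T$, it suffices to show that every alternating bicharacter $\beta:A\times A\to\mathbf G_m$ is trivial.

For $\gamma\in\Gamma$, the character $\beta(\gamma,-)$ of the unipotent group $A$ is trivial. On $\mathbf G_{a(r)}$, the pairing is a homomorphism to the Cartier dual, which has height one. So $\beta$ factors in each variable through $\mathbf G_{a(r)}/\mathbf G_{a(r-1)}=\alpha_p$. The bicharacters of $\alpha_p$ are the truncated exponentials $(a,b)\mapsto\exp(cab)$ with $c\in K$, and these are symmetric. Thus $\beta^2=1$. Also $\beta^p=1$, so $\beta=1$.

It follows that $E=T\times E_u$ with $E_u\cong E/T$. Write $x^2=\sigma+\nu$ according to this decomposition. The $p$-th power map is bijective on $\operatorname{Lie}T$, so we can choose $t\in\operatorname{Lie}T$ with $t^p=-\sigma$.

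The even part of the group algebra of $\mathbb E/T$ is the group algebra of $E/T$. So we may regard $\pi(u_i)$ and $\pi(\gamma)$ as elements $\bar u_i$ and $\bar\gamma$ of $KE_u$. They generate $KE_u$, and $\bar u_{r-1}^{\,p}=-\nu$. Define a map $\mathsf P_r\otimes K\Gamma\to K\mathbb E$ by
$$v\mapsto x,\qquad u_{r-1}\mapsto\bar u_{r-1}+t,\qquad u_i\mapsto\bar u_i\ \ (i<r-1),\qquad\gamma\mapsto\bar\gamma .$$
The images commute, and $(\bar u_{r-1}+t)^p=-x^2$. So this is an algebra map. It is a Hopf map because $t$ is primitive and $u_{r-1}$ occurs in the coproducts of the generators only through $u_{r-1}\otimes1+1\otimes u_{r-1}$.

Its image contains $x^2$, hence $KD$, hence $KT$ and $t$. The image then also contains $KE_u$. So the map is surjective. ∎

**Proof of Theorem B.** (1) Restriction and field extension preserve projectives. Conversely, suppose that $M$ is projective over all test subgroups. By (D1) and (D2), $M|_G$ is projective, which is condition (a).

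Fix an odd point. Use the notation of §4, and let $T$ be the diagonalizable part of $D$. All these groups commute with further field extension. Let $\mathbb U\subseteq\mathbb E\subseteq\mathbb H$ with $\mathbb E/\mathbb U$ unipotent. Then $\mathbb E/T$ is unipotent.

Over any $K'\supseteq K$, an elementary subgroup of $\mathbb E/T$ has the form $\mathbb E'/T$. Either $\mathbb E'$ is purely even, or it is a test supergroup by Lemma 5.1. In both cases $M_{K'}$ is injective over $\mathbb E'$, so $M_{K'}^T$ is injective over $\mathbb E'/T$. By (D2), $M^T$ is injective over $\mathbb E/T$.

If $x$ is homological, take $\mathbb E=\mathbb U$. Then $T=D$, and we find that $\ker x^2$ is free over $K[x]/(x^2)$. This is (b).

For any $x$, taking $\mathbb U/T$-invariants shows that $\ker x$ is injective over $\mathbb E/\mathbb U$. These quotients run through all unipotent subgroup schemes of $C/D$, and the same argument applies over every $K'$. So (D1) gives (c). Theorem A now shows that $M$ is injective.

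(2) Replacing $\zeta$ by its square, we may assume that it has even parity. Multiplication by $\zeta$ is a morphism $\Lambda\to\Sigma^n\Lambda$ in the stable category of all modules. Let $X$ be the homotopy colimit of
$$\Lambda\to\Sigma^n\Lambda\to\Sigma^{2n}\Lambda\to\cdots.$$
If $\zeta$ is nilpotent, then $X=0$. If $X=0$, compactness of $k$ shows that the unit $k\to\Lambda$ vanishes at a finite stage, so $\zeta$ is nilpotent. The formation of $X$ commutes with restriction and field extension. Now apply (1) to $X$. ∎

## 6. The parabolic criterion

**Proof of Theorem C(1).** Let $\mathbb G=\mathrm{GL}(2|2)$, and put
$$x=\begin{pmatrix}0&I_2\\ I_2&0\end{pmatrix},\qquad\gamma=\begin{pmatrix}u&0\\0&u\end{pmatrix},\qquad u=\begin{pmatrix}1&1\\0&1\end{pmatrix}.$$
Then $D_x$ is the scalar subgroup $\mu_p$, and $\Gamma=\langle\gamma\rangle\cong\mathbb Z/p$ fixes $x$. Let $\mathbb U=(\mu_p,kx)$ and $\mathbb E=\mathbb U\times\Gamma$. The even part of $\mathbb E$ is $E=\mu_p\times\Gamma$.

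Let $Y=k\Gamma\oplus\Pi k\Gamma$, with $\mu_p$ acting trivially. Let $x$ act by $\gamma-1$ from the even part to the odd part, and by $(\gamma-1)^{p-1}$ in the other direction. Then $Y$ is injective over $E$. It is also injective over $\mathbb U$, because $DS_xY=0$.

On the other hand, $x$ acts as zero on $Y^E\ne0$. So Lemma 2.1 gives $H^1(\mathbb E,Y)\ne0$.

Put $M=\operatorname{Ind}_{\mathbb E}^{\mathbb G}Y$. By Frobenius reciprocity, $M$ is weakly restricted. By Shapiro's lemma $H^1(\mathbb G,M)\ne0$, so $M$ is not injective.

We show that $M$ is injective over each $\mathbb L\in\{\mathbb G_r,\mathbb P_+,\mathbb P_-\}$. This gives (Z2). It also gives (Z1), since injective modules over a finite supergroup scheme are direct sums of finite-dimensional ones.

Let $W$ be an $\mathbb L$-module, and put $X=\operatorname{Ind}_{\mathbb L}^{\mathbb G}W$. This is an equivariant module over $R=k[\mathbb G/\mathbb L]$. Two applications of Shapiro's lemma and the tensor identity give
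$$H^1(\mathbb L,W\otimes M)\cong H^1(\mathbb G,X\otimes M)\cong H^1(\mathbb E,X\otimes Y).$$
We must show that the last group vanishes.

*Case $\mathbb L=\mathbb G_r$.* The subgroup $\mathbb U\subseteq\mathbb G_r$ acts trivially on $R$. The group $\Gamma$ embeds in the algebraic group $\mathbb G/\mathbb G_r$, so $R$ is free over $k\Gamma$. Hence some $f\in R$ satisfies $\sum_{i=0}^{p-1}\gamma^if=1$. By Higman's criterion, every $\Gamma$-equivariant $R$-module is projective over $k\Gamma$. Since $X\otimes Y$ is injective over $\mathbb U$,
$$H^1(\mathbb E,X\otimes Y)=H^1\bigl(\Gamma,(X\otimes Y)^{\mathbb U}\bigr)=0 .$$

*Case $\mathbb L=\mathbb P_\pm$.* Block Gaussian elimination identifies $R$ with $\Lambda(\mathfrak g_\mp^*)$, equivariantly for $G$. Let $\tau\in\mathfrak g_\mp^*$ be the trace of the off-diagonal block. It is odd and $E$-invariant.

The function $x\tau$ has constant term $\pm2$, so it is a unit of $R$. Also $x(x\tau)=x^2\tau=0$. Thus $\eta=\tau/(x\tau)$ is $E$-invariant and satisfies $x\eta=1$. Multiplication by $\eta$ on $X\otimes Y$ therefore meets the hypothesis of Lemma 2.2. So $X\otimes Y$ is a summand of $\operatorname{Ind}_E^{\mathbb E}(X\otimes Y)$, which is injective because $Y|_E$ is. ∎

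**Proof of Theorem C(2).** An injective module satisfies (Z2) by (F3), and it is a direct sum of injective hulls of simple modules. Each such hull embeds in $\operatorname{Ind}Q_0$ for some indecomposable injective $G$-module $Q_0$. Since $z$ is central in $G$, it has a single weight on $Q_0$. By (F4), it has finitely many weights on $\operatorname{Ind}Q_0$. This proves necessity.

For sufficiency, put $B_\pm=k[\mathbb G/\mathbb P_\pm]$. As a $G$-module this is $\Lambda(\mathfrak g_\mp^*)$. The modules
$$Q=B_+/k,\qquad Q'=\ker(B_-^*\to k)$$
have only positive $z$-weights.

Let $L$ satisfy (Z2). Then $L\otimes B_\pm=\operatorname{Ind}_{\mathbb P_\pm}^{\mathbb G}L$ is injective. So is $L\otimes B_-^*$, because $B_-^*$ is a summand of $B_-^*\otimes B_-\otimes B_-^*$. Condition (Z2) is preserved by tensoring with any module. Dimension shifting therefore gives
$$H^1(\mathbb G,L)\cong H^2(\mathbb G,L\otimes Q')\cong H^1(\mathbb G,L\otimes Q'\otimes Q).$$
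Iterating, and shifting once more, we find that $H^1(\mathbb G,L)$ is a quotient of
$$H^0\bigl(\mathbb G,\ L\otimes(Q'\otimes Q)^{\otimes m}\otimes Q\bigr)$$
for every $m$. If $L$ has finitely many $z$-weights, this group is zero for large $m$, since all weights of the coefficient module are then positive.

Apply this to $L=W\otimes M'$, where $W$ is simple and $M'$ is one of the given summands. By (F2), each $M'$ is injective, and hence so is their direct sum. ∎
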